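# An equivariant annulus theorem and smoothings of 4-orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove equivariant versions of Quinn's smoothing theorem and annulus theorem. Every closed locally linear 4-orbifold is smoothable in the complement of a finite set. For an action of a cyclic group it suffices to remove one free orbit, so every such action is smoothable near its singular set. The annulus theorem holds for every finite group acting linearly on $\mathbb R^4$ with a nonzero fixed vector, with the possible exception of the noncyclic rotation groups. As applications, we answer questions of Boyle, Chen and Conway on equivariant annuli and tubular neighborhoods, and we determine which orientation-reversing periodic maps of $S^4$ with a fixed point are linear.

## 1. Introduction

Topological 4-manifold theory depends on three foundational results: the annulus theorem, smoothability away from a point, and the existence of normal bundles [Qui82, FQ90]. Much less is available for locally linear group actions, whose classification has mostly been pursued for free and pseudofree actions; see the survey [Edm09]. Piecewise linear actions on 4-manifolds are smoothable by work of Lange [Lan18], but a locally linear action comes with no triangulation.

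The difficulty lies along the 1-dimensional strata. Near the strata of dimension 2 or 3, the orbit space is a manifold and the nonequivariant theory applies. Along a 1-dimensional stratum it is the product of a line with the cone on a 2-orbifold. Boyle, Chen and Conway met this problem already for involutions. They proved that an involution of $S^4$ fixing a circle is linear if the circle has an equivariant tubular neighborhood [BCC25, Theorem 1.1]. They asked whether such a neighborhood always exists, and whether there is an equivariant annulus theorem [BCC25, Questions 1.10 and 1.11].

We study these problems for arbitrary finite groups. Call a finite subgroup of $O(3)$ *exceptional* if it is a noncyclic subgroup of $SO(3)$, and *admissible* otherwise. A 1-dimensional stratum is *exceptional* if its local group is.

**Theorem 1.1.** *Let $Q$ be a closed connected locally linear 4-orbifold. There is a finite set $P$, consisting of one regular point and one point in each exceptional stratum, such that $Q-P$ is smoothable.*

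An exceptional group contains at least two involutions. Since smooth actions have equivariant tubular neighborhoods [Bre72, VI.2.2], we obtain the following.

**Corollary 1.2.** *A locally linear action of a finite group $G$ on a closed connected 4-manifold $M$ is smoothable in the complement of finitely many orbits. If there are no exceptional strata, for instance if $G$ is cyclic or has at most one involution, then it suffices to remove one free orbit. In that case, for every nontrivial subgroup $H$, the fixed-point set $M^H$ has a tubular neighborhood that is equivariant under the normalizer of $H$.*

### 1.1. An equivariant annulus theorem

The main step is an equivariant stable homeomorphism theorem. Let a finite group $G\subset O(3)$ act on $V=\mathbb R^3\times\mathbb R$ through the first factor, and set $L=0\times \mathbb R$. A *germ* is the germ at the origin of an equivariant open embedding into $V$ that fixes the origin.

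**Theorem 1.3.** *If $G$ is admissible, then every germ $h$ can be written as $k\circ A$, where $A$ is an equivariant orthogonal map and $k$ is an equivariant homeomorphism of $V$ supported in an arbitrarily small ball about the origin. If $V^G=L$ and $h$ is the identity on $L$, then $k$ and $A$ can be taken to be the identity on $L$.*

**Theorem 1.4 (Equivariant annulus theorem).** *Let $G$ be admissible and let $B\subset V$ be the unit ball. If $f\colon V\to V$ is an equivariant open embedding with $f(B)\subset\operatorname{int}B$, then $B-f(\operatorname{int}B)$ is equivariantly homeomorphic to $\partial B\times I$.*

For the trivial group these are Quinn's theorems, which we use. Among involutions, the annulus theorem was known for the antipodal map of $\mathbb R^4$ [KwS90] and for reflections [BCC25, Appendix B]. Together with the equivariant Schoenflies and collaring theorems of [BCC25], Theorem 1.4 settles the remaining cases of [BCC25, Question 1.11].

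The proof of Theorem 1.3 has two steps.

- We wrap the germ around a circle, obtaining two nested tubular neighborhoods of that circle. If the region between them is a product, then unwrapping gives the theorem. This is a version of Kirby's torus trick [Kir69], using a form of Siebenmann's twist gluing [Sie70]. The high-dimensional analysis of equivariant homeomorphisms through links goes back to Anderson–Hsiang [AH77] and Madsen–Rothenberg [MR88].
- We show that the region is a product, working one stratum at a time. Its top stratum is aspherical with abelian fundamental group, unless $G=\{\pm1\}$. In that case there are three possible surgery obstructions. Two vanish in a double cover, and the third is the normal invariant of a self-equivalence of $\mathbb RP^2\times I$.

### 1.2. Applications to involutions and to periodic maps of $S^4$

The next result answers both parts of [BCC25, Question 1.10].

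**Theorem 1.5.** *Every 1-dimensional component of the fixed-point set of a locally linear involution on a closed 4-manifold has an equivariant tubular neighborhood. It has at most two up to equivariant ambient isotopy.*

When the neighborhood is orientable there are therefore exactly two, by [BCC25, Theorem 1.3]. Also, the hypothesis can be removed from [BCC25, Theorem 1.1]. The resulting statement extends to all periods.

**Theorem 1.6.** *Let $g$ be an orientation-reversing, locally linear, periodic homeomorphism of $S^4$ with a fixed point. Then $g$ is conjugate to an orthogonal map if and only if the fixed-point set of every nontrivial power of $g$ is an unknotted sphere.*

### 1.3. An open question

We do not know whether the exceptional groups are really exceptions.

**Question 1.7.** Does Theorem 1.3 hold for the noncyclic subgroups of $SO(3)$?

A positive answer would allow $P$ to be a single point in Theorem 1.1. Our proof does not apply, because the top stratum that arises has fundamental group $F_2\times\mathbb Z$. According to the preprint [OAI26], the disk embedding theorem fails for this group.

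**Organization.** Section 2 collects background. Section 3 deduces Theorems 1.3 and 1.4 from a product theorem, which is proved in Section 4. Section 5 proves Theorem 1.1, and Section 6 proves Theorems 1.5 and 1.6.

**Conventions.** Actions are effective and locally linear, and submanifolds are locally flat. Manifolds need not be orientable. We write $I=[0,1]$, and $\operatorname{ks}$ for the Kirby–Siebenmann invariant.

## 2. Orbifolds and their links

This section fixes terminology, lists the links of 1-dimensional strata, and states the results from 4-manifold topology that we use most.

### 2.1. Locally linear orbifolds

A *chart* on a space $Q$ is an open embedding $U/H\to Q$, where $H\subset O(4)$ is finite and $U\subset\mathbb R^4$ is open and invariant. Two charts are *compatible* if their transition map lifts locally to homeomorphisms that conjugate the stabilizers. A *locally linear 4-orbifold* is a second countable Hausdorff space with a maximal atlas of compatible charts. It is *closed* if it is compact.

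A *smoothing* of an open subset is a subatlas covering it for which the lifts are diffeomorphisms. Smoothings of an orbit space $M/G$ are the same as invariant smooth structures on $M$.

The stabilizer of a point in a chart is its *local group*. Topologically conjugate representations of dimension four are linearly conjugate [CS99], so the local group is well defined up to conjugacy in $O(4)$. The *strata* are the components of the sets on which this conjugacy class is constant. Those of dimension at least two are:

- the *regular* stratum, with trivial local group;
- the 3-dimensional *mirror* strata, whose local group is generated by a reflection;
- the 2-dimensional *cone* strata, with a cyclic group of rotations;
- the 2-dimensional *corner* strata, with a dihedral group generated by two reflections.

Near these strata, $Q$ is a manifold whose boundary consists of the mirror and corner points. A homeomorphism is *stratified* if it preserves the conjugacy classes of the local groups.

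### 2.2. Links

For a finite group $G\subset O(3)$, set $O=S^2/G$. Let $F\subset O$ be the complement of small open disks about the cone points. The classification of spherical 2-orbifolds gives the following possibilities.

| $O$ | $F$ |
|---|---|
| $S^2$ | $S^2$ |
| $\mathbb RP^2$ | $\mathbb RP^2$ |
| sphere with two cone points | annulus |
| projective plane with one cone point | Möbius band |
| disk with no cone point and 0, 2 or 3 corners | disk |
| disk with one cone point and 0 or 1 corner | annulus |
| sphere with three cone points | pair of pants |

The last row consists of the exceptional groups. Write $\operatorname{Isom}(O)=N_{O(3)}(G)/G$. Inspection of the table gives two facts.

**(I1)** If $O$ has corners, then every combinatorial symmetry of the polygon $\partial O$ that preserves the orders of the corners is induced by an isometry. This includes the flip of a polygon with one corner.

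**(I2)** If $O$ has no corners and $F$ is a disk, an annulus or a Möbius band, then $\operatorname{Isom}(O)$ contains a copy of $O(2)$ whose orbits include the components of $\partial F$. Its circle subgroup goes once around each of them. If there are two cone points, a further isometry exchanges them.

### 2.3. Results of Freedman and Quinn

**Theorem 2.1** ([Qui82], [FQ90, Sections 9.3, 11.5 and 8.2]).

1. *Let $\Sigma$ be a properly embedded surface in a 4-manifold and let $K\subset\Sigma$ be closed. An extendable normal vector bundle given near $K$ agrees near $K$ with a normal vector bundle of $\Sigma$.*
2. *A homotopy equivalence between compact aspherical 4-manifolds with abelian fundamental group that is a homeomorphism on the boundary is homotopic rel. boundary to a homeomorphism.*
3. *A smooth structure given near the boundary of a connected 4-manifold agrees near the boundary with a smooth structure on the complement of an interior point.*

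The open disk bundle of a normal bundle is extendable, and we only use normal bundles of this kind. We also use the analogue of (1) for collars [KS77, Essay I, Appendix A], and the relative existence and uniqueness of smooth structures in dimensions at most three [Moi77].

## 3. The stable homeomorphism theorem

This section proves Theorems 1.3 and 1.4, assuming Proposition 3.2.

Call a germ *stable* if it has the form $k\circ A$, with $k$ equivariant and compactly supported and $A$ equivariant and orthogonal. Stable germs form a subgroup of the group of germs. Conjugating $k$ by a radial homeomorphism makes its support as small as we wish without changing its germ.

### 3.1. Wrapping a germ around a circle

Set $S^1=\mathbb R/\mathbb Z$ and $C=0\times S^1\subset\mathbb R^3\times S^1$.

**Lemma 3.1.** *Let $h$ be a germ that is the identity on $L$. There is an equivariant open embedding $\bar h$ of a neighborhood of $C$ into $\mathbb R^3\times S^1$ that is the identity on $C$ and has germ $h$ at $(0,0)$.*

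*Proof.* Represent $h$ by an embedding defined near $0\times[-\delta,\delta]$. Let $\tau_c$ be translation by $c$ along $L$, and let $h_c$ be the germ of $\tau_{-c}h\tau_c$ at the origin.

For $-\delta\le a<b\le\delta$, choose a homeomorphism $\lambda$ of $\mathbb R$ with $\lambda(0)=a$ and $\lambda(1)=b$ that is a translation near $0$ and near $1$. Set
$$p_{a,b}=(\operatorname{id}\times\lambda)^{-1}\circ h\circ(\operatorname{id}\times\lambda).$$
This map is defined near $0\times I$ and is the identity on $L$. Its germ at $0$ is $h_a$, and its germ at $1$ is the translate of $h_b$. Now consider
$$q=p_{0,\delta}\circ p_{-\delta,\delta}^{-1}\circ p_{-\delta,0}.$$
Its germ at $0$ is $h_0h_{-\delta}^{-1}h_{-\delta}=h$. Its germ at $1$ is the translate of $h_\delta h_\delta^{-1}h_0=h$. Thus $q$ defines a local homeomorphism near $C$. Being the identity on the compact set $C$, it is injective on a smaller neighborhood. ∎

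We also write $\bar h$ for the induced map of orbit spaces. For small $\varepsilon$, consider the nested tubes
$$N_1=(D^3/G)\times S^1,\qquad N_0=\bar h\big((\varepsilon D^3/G)\times S^1\big)\subset\operatorname{int}N_1.$$
Set $W=N_1-\operatorname{int}N_0$ and $Y=O\times S^1$. The two ends of $W$ are parametrized by
$$j_0,j_1\colon Y\to W,\qquad j_0(x,s)=\bar h(\varepsilon x,s),\quad j_1(x,s)=(x,s).$$

A *rigid map* of $Y$ is a map $\alpha(x,s)=(a(s)x,s)$, where $a$ is a loop in $\operatorname{Isom}(O)$ that is constant near $s=0$. It extends radially over $N_1$. Note that lifting $\bar h$ to a finite cover $\mathbb R/n\mathbb Z$ of the circle does not change its germ at $(0,0)$.

**Proposition 3.2.** *Let $G$ be admissible and nontrivial. After passing to a finite cover of $S^1$, there are a rigid map $\alpha$ and a stratified homeomorphism $\Phi\colon Y\times I\to W$ with $\Phi|_{Y\times0}=j_0$ and $\Phi|_{Y\times1}=j_1\circ\alpha$.*

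### 3.2. Proof of Theorems 1.3 and 1.4

*Proof of Theorem 1.3.* By [Qui82] we may assume that $G$ is nontrivial, so that $\dim V^G\le3$. The stable homeomorphism theorem in these dimensions writes $h|_{V^G}$ as $k_0A_0$, with $k_0$ compactly supported and $A_0$ orthogonal. Running the Alexander isotopy of $k_0$ in the normal direction extends $k_0A_0$ to a stable germ of $V$. We may therefore assume that $h$ is the identity on $L$.

Apply Lemma 3.1 and Proposition 3.2. Identify $Y\times I$ radially with the complement of the open $\varepsilon$-tube in $N_1$, and define
$$u=(\bar h\cup\Phi)\circ\alpha^{-1}\colon N_1\to N_1.$$
This homeomorphism is the identity on $C$ and on $Y$. Near $(0,0)$ it is induced by $hA^{-1}$, where $A\in N_{O(3)}(G)$ represents $a(0)$ and acts trivially on $L$. Every stratum of $N_1-C$ meets $Y$, so $u$ takes each such stratum to itself. Hence $u$ preserves orbit types.

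Let $\tilde u$ be the lift of $u$ to $(D^3/G)\times\mathbb R$ that is the identity on $L$. On $O\times\mathbb R$ it is a translation by some $c$. Compose it with $(x,s)\mapsto(x,s-c\beta(|x|))$, where $\beta$ vanishes near $0$ and $\beta(1)=1$. Now $\tilde u$ is the identity on $O\times\mathbb R$.

Embed $D^3\times\mathbb R$ in $V$ by $(x,s)\mapsto(r(s)x,t(s))$. Here $t\colon\mathbb R\to(-1,1)$ is a homeomorphism that is the identity near $0$. The function $r$ is positive, equals $1$ near $0$, and tends to $0$ at $\pm\infty$. Since $\tilde u$ preserves the two ends, its conjugate extends by the identity to a compactly supported homeomorphism $\bar k$ of $V/G$. This homeomorphism preserves orbit types and has the same germ as $\tilde u$.

The Alexander isotopy from the identity to $\bar k$ also preserves orbit types. Palais's covering homotopy theorem [Bre72, II.7.3] lifts such a homotopy to an equivariant one. The lift ends at a compactly supported equivariant homeomorphism $k$ covering $\bar k$, and $k$ is the identity on $L$.

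It remains to identify $k^{-1}h$. The germ $A^{-1}k^{-1}h$ covers the identity of $V/G$. On each component of the free part of a small ball, it therefore agrees with an element of $G$. This element cannot change across a mirror, because the germ is injective. Thus $k^{-1}h$ lies in $AG$. It is orthogonal, equivariant, and the identity on $L$. ∎

The passage to the annulus theorem is the one found by Brown and Gluck [BG64].

*Proof of Theorem 1.4.* After composing with an equivariant homeomorphism supported in $\operatorname{int}B$, we may assume that $f(0)=0$. Theorem 1.3 gives an equivariant homeomorphism supported in $\operatorname{int}B$ that takes $f(\delta B)$ to $\delta B$, for some small $\delta$. A radial homeomorphism, conjugated by $f$, takes $f(B)$ to $f(\delta B)$ and is also supported in $\operatorname{int}B$. Hence $B-f(\operatorname{int}B)\cong B-\operatorname{int}\delta B$ equivariantly. ∎

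## 4. The region between two tubes

This section proves Proposition 3.2. We first show that $W$ is a stratified $h$-cobordism. We then treat the case where $F$ is aspherical, and finally the case $F=\mathbb RP^2$.

### 4.1. The homotopy type of $W$

**Lemma 4.1.** *The maps $j_0$ and $j_1$ are homotopy equivalences, and so are their restrictions to the points with any prescribed set of orbit types. Their compositions with the projection $W\to S^1$ are homotopic.*

*Proof.* Choose tubes $N_1\supset N_0\supset N_2\supset N_3$, where $N_2$ is a radial shrinking of $N_1$ and $N_3$ is a radial shrinking of $N_0$. Write $N_i^*=N_i-C$. The inclusions $N_2^*\to N_1^*$ and $N_3^*\to N_0^*$ are homotopy equivalences. It follows that $N_0^*\to N_1^*$ is one as well.

Moreover, $j_i\colon Y\to N_i^*$ is a homotopy equivalence for $i=0,1$, and $N_1^*$ deformation retracts onto $W$. All the deformations involved preserve orbit types, which gives the first statement. For the second, let $\varepsilon$ tend to zero. ∎

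### 4.2. The aspherical case

Assume that $F$ is a disk, an annulus or a Möbius band. Then $W$ is a compact 4-manifold. Its boundary is the union of $j_0(Y)$, $j_1(Y)$ and the set $T$ of mirror and corner points. By Lemma 4.1, the cone strata are annuli in $W-T$ and the corner strata are annuli in $T$, each running from $j_0(Y)$ to $j_1(Y)$. Let $W^\circ$ be the complement of the cone annuli.

*Step 1: the mirrors.* Suppose that $\partial O\neq\emptyset$. By Lemma 4.1, $T$ is an $h$-cobordism between tori. It is therefore a product, by [Hem76, Theorem 10.2] and the Poincaré conjecture. The corner annuli are disjoint and incompressible, so they can be made vertical [Wal68, Lemma 3.4].

We obtain a homeomorphism $\Psi\colon\partial O\times S^1\times I\to T$ with $\Psi_0=j_0$ that takes the corner circles times $I$ to the corner annuli. Set $\psi=j_1^{-1}\Psi_1$. This is a stratified homeomorphism of the torus $\partial O\times S^1$, and it commutes up to homotopy with the projection to $S^1$.

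*Step 2: the rigid map.* We assert that there is a rigid map $\alpha$ with the following properties.

1. The maps $j_0$ and $j_1\alpha$ send each cone circle of $Y$ into the same annulus.
2. They induce the same map $H_1(F\times S^1)\to H_1(W^\circ)$.
3. If $\partial O\ne\emptyset$, then $\alpha^{-1}\psi$ is isotopic to the identity through stratified homeomorphisms.

Suppose first that $O$ has corners. The map $\psi$ permutes the corner circles and the annuli between them, and so determines a symmetry of the polygon $\partial O$. Use (I1) to realize this symmetry by a constant rigid map $\alpha$. Then $\alpha^{-1}\psi$ preserves each corner circle together with its orientation and its sides, and it acts trivially on $H_1(\partial O\times S^1)$. This gives (3). Property (2) follows because $H_1(\partial O\times S^1)\to H_1(F\times S^1)$ is onto. Property (1) holds because there is at most one cone point.

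Suppose now that $O$ has no corners. If there are two cone points, exchange them if necessary to arrange (1). Consider the automorphism $\phi=j_{1*}^{-1}j_{0*}$ of $H_1(F\times S^1)$, or of $H_1(\partial O\times S^1)$ when $F$ is a disk. This group has a basis $\mu,\lambda$, where $\mu$ comes from the first factor and $\lambda$ from $S^1$. By Lemma 4.1,
$$\phi(\mu)=\pm\mu,\qquad\phi(\lambda)=\lambda+e\mu$$
for some integer $e$. When $F$ is a Möbius band, $e$ is even because $\phi$ preserves $w_1$. By (I2), $\phi$ is induced by a rigid map that preserves each cone circle.

This gives (2); when $F$ is a disk, (2) already follows from Lemma 4.1. It also gives (3), since homeomorphisms of a torus are determined up to isotopy by their action on homology. The assertion is proved.

From now on we write $j_1$ for $j_1\alpha$. Using (3), we arrange that $\Psi_1=j_1$.

*Step 3: the cone annuli.* Let $D\subset O$ be the disk about a cone point. The maps $j_0$ and $j_1$, together with collars, give a normal disk bundle near both ends of the corresponding annulus. Theorem 2.1(1) extends these to disjoint normal disk bundles of the cone annuli in $W-T$.

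Parametrize each of them by a bundle map $\Xi\colon D\times S^1\times I\to W$ with $\Xi_0=j_0$. The group $H_1(\partial D\times S^1)$ injects into $H_1(F\times S^1)$. By (2), the bundle map $j_1^{-1}\Xi_1$ therefore acts trivially on $H_1(\partial D\times S^1)$. It is thus isotopic to the identity through bundle maps, and we arrange that $\Xi_1=j_1$.

*Step 4: the top stratum.* Let $X$ be the closure of the complement of these disk bundles in $W$. The maps $j_0,j_1,\Psi$ and $\Xi$ combine into a homeomorphism
$$\Phi_\partial\colon\partial(F\times S^1\times I)\to\partial X.$$
Lemma 4.1 shows that $j_0\colon F\times S^1\to X$ is a homotopy equivalence. In particular $X$ is aspherical with free abelian fundamental group. Consequently $\Phi_\partial$ extends to a map $F\times S^1\times I\to X$ if the homomorphism it induces to $H_1(X)$ factors through $H_1(F\times S^1\times I)$.

If $\partial F$ is connected, the first homology of $\partial(F\times S^1\times I)$ is generated by that of the two ends. The factorization then follows from (2).

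If $F$ is an annulus, there is one further generator $\gamma=\partial(b\times\{0\}\times I)$, where $b$ is a spanning arc of $F$. We need $\Phi_\partial(\gamma)$ to vanish in $H_1(X)$. In this case $O$ has a cone point, and we may precompose the corresponding map $\Xi$ with
$$(z,s,t)\mapsto(e^{2\pi i mt}z,\ s+m't,\ t),\qquad m,m'\in\mathbb Z.$$
This leaves both ends unchanged. It alters the class of $\Phi_\partial(\gamma)$ by an arbitrary element in the image of $H_1(\partial D\times S^1)$. That image is all of $H_1(X)$, so we can make the class vanish.

The resulting extension is a homotopy equivalence because it restricts to $j_0$. Theorem 2.1(2) replaces it by a homeomorphism rel. boundary. Gluing in the maps $\Xi$ gives $\Phi$, and proves Proposition 3.2 in this case. ∎

### 4.3. The antipodal case

Assume that $G=\{\pm1\}$, so that $Y=\mathbb RP^2\times S^1$. We need two lemmas about self-equivalences.

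**Lemma 4.2.** *The space of self-homotopy equivalences of $\mathbb RP^2$ is connected and has finite fundamental group.*

*Proof.* A self-equivalence lifts to a unique odd map $S^2\to S^2$ of degree one. Odd maps are the sections of the bundle $S^2\times_{\pm1}S^2\to\mathbb RP^2$. By obstruction theory, homotopy classes of sections are distinguished by $H^2(\mathbb RP^2;\mathbb Z^w)\cong\mathbb Z$, and hence by their degree. The fundamental group of each component has order at most
$$|H^1(\mathbb RP^2;\mathbb Z^w)|\cdot|H^2(\mathbb RP^2;\pi_3S^2)|=4.$$
Here we used that the antipodal map acts trivially on $\pi_3S^2$. ∎

Let $f$ be a homotopy equivalence to a compact manifold $Z$ that is a homeomorphism on the boundary. Its normal invariant is a map $Z/\partial Z\to\mathrm{G/TOP}$. Write $\kappa(f)\in H^2(Z,\partial Z;\mathbb Z/2)$ for the pullback of the generator of $H^2(\mathrm{G/TOP};\mathbb Z/2)$. Its value on a properly embedded surface $E$ is the Kervaire invariant of the transverse preimage $f^{-1}(E)\to E$ [Wall99, Chapter 13B].

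The next lemma uses Novikov's pinching construction. Self-equivalences of $S^1\times\mathbb RP^n$ and their normal invariants are studied in [JK11].

**Lemma 4.3.** *There is a self-homotopy equivalence $p$ of $\mathbb RP^2\times I$ that is the identity on the boundary and satisfies $\kappa(p)\ne0$.*

*Proof.* Set $Z=\mathbb RP^2\times I$ and $E=\mathbb RP^1\times I$. Collapse the boundary of a small interior ball disjoint from $E$, and define
$$p\colon Z\to Z\vee S^3\xrightarrow{\ \operatorname{id}\vee\,\sigma\eta\ }Z.$$
Here $\eta\colon S^3\to S^2$ is the Hopf map and $\sigma$ is the double cover of a level $\mathbb RP^2\times\{t\}$. The map $p$ is the identity on $\pi_1$ and $\pi_2$, so it is a homotopy equivalence. Since vector bundles over $S^3$ are trivial, $p$ is covered by a map of stable normal bundles that is the identity outside the ball.

The preimage of $E$ is the disjoint union of $E$ and the torus $\eta^{-1}(c)$, where $c=\sigma^{-1}(E)$ is a great circle. Choose a stable framing of $E$. The Kervaire invariant we seek is the Arf invariant of the induced framing of this torus.

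The circle $c$ is framed as the connected double cover of a framed circle. It therefore has the Lie framing, and represents $\eta\in\pi_1^s$. The framing of $\eta^{-1}(c)$ is pulled back from that of $c$, so the torus represents the composite $\eta^2\in\pi_2^s$. This class has Arf invariant one. ∎

*Proof of Proposition 3.2 for $G=\{\pm1\}$.* By Lemma 4.1, the self-equivalence $j_1^{-1}j_0$ of $Y$ is homotopic to a map $(x,s)\mapsto(\phi_s(x),s)$, where $\phi_s$ is a loop of self-equivalences of $\mathbb RP^2$. By Lemma 4.2, after passing to a finite cover of $S^1$ it is homotopic to the identity. There is then a homotopy equivalence
$$f\colon W\to Y\times I$$
that restricts to $j_0^{-1}$ and $j_1^{-1}$ on the boundary. It is simple because $\operatorname{Wh}(\mathbb Z/2\times\mathbb Z)=0$ [BM67].

We first make the normal invariant of $f$ trivial. We have
$$\kappa(f)\in H^2(Y\times I,\partial;\mathbb Z/2)\cong H^1(\mathbb RP^2;\mathbb Z/2)\oplus H^1(S^1;\mathbb Z/2).$$
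Pass to a further double cover of $S^1$. This kills the second component of $\kappa(f)$. It also kills $\operatorname{ks}(W)\in H^4(W,\partial W;\mathbb Z/2)$.

If the first component is nonzero, modify $f$ on a collar of $\partial W$ by stacking it with $p\times\operatorname{id}_{S^1}$. Normal invariants add under stacking, so Lemma 4.3 gives $\kappa(f)=0$. Neither $W$ nor the boundary values of $f$ have changed.

The normal invariant now lifts to the 3-connected cover of $\mathrm{G/TOP}$, and a lift is classified by an element of $H^4(Y\times I,\partial;\mathbb Z)$. The mod 2 reduction of this element is $\operatorname{ks}(W)=0$. Since $Y$ is nonorientable, the group is $\mathbb Z/2$ and reduction is injective. Hence $f$ is normally bordant rel. boundary to the identity.

The surgery obstruction of the bordism lies in
$$L_5(\mathbb Z[\mathbb Z/2\times\mathbb Z],w)\cong L_5(\mathbb Z[\mathbb Z/2],-)\oplus L_4(\mathbb Z[\mathbb Z/2],-)=0\oplus\mathbb Z/2.$$
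The second summand is included by taking products with $S^1$, and it is detected by the Kervaire invariant; see [Sha69] and [Wall99, Theorem 13A.1].

Let $K\to D^2$ be the normal map of Kervaire invariant one from a punctured torus. As $\chi(\mathbb RP^2)$ is odd, $\mathbb RP^2\times K\to\mathbb RP^2\times D^2$ also has Kervaire invariant one [Wall99, Theorem 13B.5]. Thus $Y\times K\to Y\times I\times I$ represents the generator. After stacking the bordism with this normal map if necessary, its obstruction vanishes.

Five-dimensional surgery yields an $s$-cobordism rel. boundary between $W$ and $Y\times I$. The fundamental group is abelian, so this $s$-cobordism is a product [FQ90, Theorem 7.1A]. This gives $\Phi$, with $\alpha=\operatorname{id}$. ∎

## 5. Smoothing 4-orbifolds

This section proves Theorem 1.1 by extending a smoothing over the strata in order of increasing dimension. Theorem 1.3 is used for the 1-dimensional strata. For those of dimension 2 and 3 we work in the orbit space, as in [BCC25, Proposition 2.4].

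**Lemma 5.1.** *Let $K_1$ and $K_2$ be closed subsets of an orbifold. Smoothings near $K_1$ and near $K_2$ that agree near $K_1\cap K_2$ combine to give a smoothing near $K_1\cup K_2$.*

*Proof.* Suppose they agree on an open set $U\supset K_1\cap K_2$. The closed sets $K_i-U$ are disjoint, so they have disjoint open neighborhoods $U_i$ inside the respective smoothed regions. The smoothings combine on $U_1\cup U\cup U_2$. ∎

**Lemma 5.2.** *Let $J$ be a closed arc in a 1-dimensional stratum with local group $H$, and suppose that a smoothing is given near $\partial J$.*

1. *If $H$ is admissible, there is a smoothing near $J$ that agrees with the given one near $\partial J$.*
2. *For any $H$ and any interior point $x\in J$, there is such a smoothing near $J-\{x\}$ in $Q-\{x\}$.*

*Proof.* Write $\partial J=\{v_0,v_1\}$ and choose a smooth chart $V/H\to Q$ centered at $v_0$. Cover $J$ by finitely many charts. In each of them we can push along the stratum by a compactly supported homeomorphism of the form $(y,s)\mapsto(y,\lambda_{|y|}(s))$. A composition of such pushes, each equal to the identity near $v_0$, stretches the original chart over all of $J$. We obtain a chart $\varphi\colon V/H\to Q$ that contains $J$ and is smooth near $v_0$.

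In the same way there is a chart that contains $J$ and is smooth near $v_1$. Using the first chart near $[v_0,x)$ and the second near $(x,v_1]$ proves (2), by Lemma 5.1.

For (1), translate so that $\varphi(0)=v_1$, and choose a smooth chart $\varphi'$ centered at $v_1$. After a linear change of coordinates, $\varphi^{-1}\varphi'$ lifts to an $H$-equivariant germ. Theorem 1.3 writes this germ as $kA$, where the support of $k$ misses the preimage of $v_0$. The chart $\varphi k$ contains $J$. It agrees with $\varphi$ near $v_0$ and with $\varphi'A^{-1}$ near $v_1$, so it defines the required smoothing. ∎

*Proof of Theorem 1.1.* Let $Q_i$ be the union of the strata of dimension at most $i$.

*Strata of dimension at most one.* Use charts to smooth $Q$ near each point of $Q_0$, and near a small arc in each stratum that is a circle. What remains of $Q_1$ is a finite disjoint union of arcs, one in each 1-dimensional stratum. Let $P_1$ consist of an interior point of each exceptional arc, and set $Q'=Q-P_1$. Lemmas 5.1 and 5.2 give a smoothing near $Q_1\cap Q'$.

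*Strata of dimension two and three.* Let $i\in\{2,3\}$, and suppose that an open neighborhood $U$ of $Q_{i-1}\cap Q'$ has been smoothed. Choose a smaller neighborhood $K\subset U$ that is closed in $Q'$. Let $\Sigma$ be an $i$-dimensional stratum with local group $H$. The set $\Sigma-\operatorname{int}K$ is closed in $Q'$. By Lemma 5.1, it suffices to find a smoothing near $\Sigma$ that agrees with the given one near $\Sigma\cap K$.

Over $\Sigma\cap U$, a Riemannian metric provides a smooth tubular neighborhood with fiber $\mathbb R^{4-i}/H$ and structure group $N_{O(4-i)}(H)/H$. We extend it topologically from a neighborhood of $\Sigma\cap K$ to all of $\Sigma$.

- For a cone stratum, the fiber is a plane and the structure group is $O(2)$. The extension is given by Theorem 2.1(1).
- For a mirror stratum, the fiber is a half-line, and we extend a collar.
- For a corner stratum, identify the fiber with $\mathbb R\times[0,\infty)$ so that the structure group acts by changing the sign of the first coordinate. A tubular neighborhood is then a normal line bundle of $\Sigma$ in the boundary 3-manifold, together with a collar on its total space. Extend the line bundle by cutting along $\Sigma$ and extending a collar. Then extend the collar on its total space.

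As $\dim\Sigma\le3$, the smooth structure on $\Sigma$ extends from a neighborhood of $\Sigma\cap K$, and the smooth structure on the bundle then extends too. The bundle charts are compatible with the atlas of $Q$. Indeed, over a small disk in $\Sigma$, the uniformizing cover is determined by the stratified orbit space. It is a cyclic branched cover in the first case, and is obtained by gluing copies along mirrors in the other two. The bundle charts therefore give the required smoothing.

*The regular stratum.* We now have a smoothing on an open neighborhood $U$ of the singular set of $Q'$. Let $R$ be the regular stratum. Cover $Q'-U$ by a nonempty family of closed balls in $R$ that is locally finite in $Q'$. The stratum $R$ is connected, and every point of $P_1$ has arbitrarily small neighborhoods that meet $R$ in a connected set. We can therefore join the balls by a locally finite family of arcs in $R$. The result is a connected set $X_1\subset R$ that is closed in $Q'$ and contains $Q'-U$.

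Choose a function $\rho\colon Q'\to I$ that vanishes near the singular set, equals $1$ near $X_1$, and is smooth on $U$. For a regular value $c\in(0,1)$, let $X$ be the component of $\rho^{-1}[c,1]$ containing $X_1$. It is a connected 4-manifold, smoothed near its boundary, and $Q'-\operatorname{int}X\subset U$. Theorem 2.1(3) extends the smoothing over $X$ minus a point. ∎

## 6. Applications

This section proves Theorems 1.5 and 1.6.

### 6.1. Tubular neighborhoods of fixed circles

We use the following consequence of [BCC25, Theorem 7.5 and Remark 7.6]. Suppose that an involution of $S^4$ fixes a circle with an equivariantly framed tubular neighborhood, and that the orbit space of the exterior has $\operatorname{ks}=0$. Then the identification of the boundary of the exterior with $S^2\times S^1$ extends, possibly after a Gluck twist, to an equivariant homeomorphism of the exterior with $S^2\times D^2$.

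*Proof of Theorem 1.5.* Existence follows from Corollary 1.2. Let $N_0$ and $N_1$ be closed equivariant tubular neighborhoods of the fixed circle $C$. Shrink $N_0$ into $\operatorname{int}N_1$, and let $d(N_0,N_1)\in\mathbb Z/2$ be the Kirby–Siebenmann invariant of the orbit space of the region between them.

Additivity of $\operatorname{ks}$ shows that $d$ is independent of the shrinking, and that $d(N_0,N_2)=d(N_0,N_1)+d(N_1,N_2)$. Among any three neighborhoods, two thus satisfy $d=0$. It suffices to prove that $d(N_0,N_1)=0$ implies that $N_0$ and $N_1$ are isotopic.

By Theorem 1.3 and the Alexander trick, a small equivariant isotopy makes the two bundle structures agree near a point of $C$. The two bundles have the same first Stiefel–Whitney class. Hence they can be trivialized over a complementary arc $J$ so that the transition map
$$h\colon\varepsilon D^3\times J\to D^3\times J$$
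is the identity near both ends.

Let $Z$ be the closure of the complement of the image of $h$. Its boundary is identified with $S^2\times\partial(J\times I)$, and $\operatorname{ks}(Z/{\pm1})=d(N_0,N_1)=0$. As in Lemma 4.1, $Z\simeq S^2$. Thus $Z\cup(D^3\times S^1)$ is a homotopy 4-sphere, and so it is $S^4$ by Freedman's theorem.

The result quoted above gives an equivariant homeomorphism $S^2\times J\times I\to Z$ that extends the boundary identification up to a Gluck twist. The twist can be supported in the face $S^2\times J\times1$, where it is absorbed by changing the trivialization of $N_1$. Consequently $h$ extends to an equivariant homeomorphism of $D^3\times J$ that is the identity on the boundary. Its Alexander isotopy, extended by the identity, carries $N_0$ to a radial shrinking of $N_1$ by a bundle isomorphism. ∎

### 6.2. Periodic maps of the 4-sphere

*Proof of Theorem 1.6.* The condition is clearly necessary, so assume that it holds. At a fixed point, $g$ has the form $1\oplus(-1)\oplus R$, where $R$ is a rotation of the plane.

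If $R=\operatorname{id}$, then $g$ is an involution fixing a 3-sphere, and it is linear by the Schoenflies theorem. Otherwise $g$ fixes a circle $C$, which has an equivariant tubular neighborhood $N$ by Corollary 1.2. If $R=-\operatorname{id}$, the result follows from [BCC25, Theorem 1.1].

We therefore assume that $R$ has order greater than two. Let $2m$ be the order of $G=\langle g\rangle$. The fixed-point sets of the powers of $g$ are spheres containing $C$, so they can be read off from the local model. There are two cases.

- If $R$ has even order, the singular set is the 2-sphere $S=\operatorname{Fix}(g^2)$, and $F$ is a Möbius band.
- If $R$ has odd order, the singular set is the union of $S$ and the 3-sphere $\Sigma=\operatorname{Fix}(g^m)$. These meet in $C$, and $F$ is an annulus.

In both cases $g$ exchanges the two halves of $S-C$. The normal bundle of $C$ is orientable, and it is the sum of a real line bundle and a complex line bundle on which $g$ acts by $R$. Hence $N\cong D^3\times S^1$ equivariantly.

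The two disks of $S-\operatorname{int}N$ project to a single disk $\Delta$ in $(S^4-\operatorname{int}N)/G$. Theorem 2.1(1) extends the product normal bundle of $\partial\Delta$ over $\Delta$. This bundle lifts to $S^4$. After rotating the trivialization of $N$, we may assume that the normal framing over the boundary extends over a lift of $\Delta$, and hence over $\Delta$. Let $X$ be the exterior of $\Delta$.

We assert that $F\to X$ is a homotopy equivalence. In the first case, the $G$-cover of $X$ is homotopy equivalent to $S^4-S$. Since $S$ is unknotted, this is a homotopy circle generated by a meridian. The $G$-cover of $F$ is an annulus whose core is a meridian, and the assertion follows.

In the second case, let $B$ be the closure of one side of $\Sigma$. Folding along $\Sigma$ exhibits $B-S$ as a retract of $S^4-S$ that contains a meridian. The same argument then applies to the $\langle g^2\rangle$-cover of $X$, which is homotopy equivalent to $B-S$.

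Next we identify $\partial X$ with $\partial(F\times D^2)$. In the first case, the framing of $\Delta$ already does this. In the second case, $\partial X$ also contains $T=(\Sigma-\operatorname{int}N)/\langle g^2\rangle$. By the solution of the Smith conjecture [MB84], $T$ is a solid torus whose first homology is generated by $\partial O$. Thus $H_1(T)\to H_1(X)$ is an isomorphism. The curve $\{\mathrm{pt}\}\times S^1$ is null-homologous in $X$, being parallel to $\partial\Delta$ in the chosen framing. It is therefore a meridian of $T$, and $T\cong\partial O\times D^2$ compatibly with the boundary.

The fundamental group of $\partial(F\times D^2)$ is that of $F$. The identification of boundaries thus extends to a homotopy equivalence $F\times D^2\to X$, and then to a homeomorphism by Theorem 2.1(2).

Gluing back $N/G$ and the normal bundle of $\Delta$ gives a stratified homeomorphism from the orbit space of the linear model to $S^4/G$. Since $\pi_1(X)$ is carried by $F\subset\partial N/G$, this homeomorphism lifts to an equivariant homeomorphism extending the trivialization of $N$. In the second case, one lifts over $B$ and extends by reflection. The lift is the required conjugacy. ∎
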